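\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\mbz}{\mathbb Z}
\newcommand{\mbq}{\mathbb Q}
\newcommand{\mbc}{\mathbb C}
\newcommand{\mbp}{\mathbb P}
\newcommand{\mco}{\mathcal O}
\newcommand{\mcX}{\mathcal X}
\newcommand{\mcW}{\mathcal W}
\newcommand{\mcL}{\mathcal L}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Finiteness of Calabi--Yau threefolds of type III}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Calabi--Yau threefolds admitting a projective degeneration with two-dimensional dual complex form finitely many deformation types. No bound is assumed on the polarization or on the number of components. In particular, smoothing projective $d$-semistable Calabi--Yau threefolds of type III produces only finitely many families.
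\end{abstract}
\maketitle

\section{Introduction}

In this note a Calabi--Yau threefold is a smooth complex projective threefold $X$ with $K_X\sim0$ and $h^1(X,\mco_X)=h^2(X,\mco_X)=0$. A basic question, going back to S.-T.\ Yau, is whether they form finitely many deformation types.

One general source of examples is smoothing. V.\ Kulikov and R.\ Friedman described the normal crossing degenerations of $K3$ surfaces and their smoothings (\cite{Ku,Fr}), and Y.\ Kawamata and Y.\ Namikawa proved a smoothing theorem in higher dimensions (\cite{KaNa}). N.-H.\ Lee used it to construct Calabi--Yau threefolds from normal crossing varieties of type III, that is, with two-dimensional dual complex (\cite{Lee1}). Without projectivity, smoothing gives threefolds with arbitrarily large $b_2$, by K.\ Hashimoto and T.\ Sano (\cite{HaSa}). Lee has asked whether it can give infinitely many topological types in the projective case (\cite[\S5]{Lee2}). We settle this for type III.

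\begin{theorem}\label{main}
The Calabi--Yau threefolds that are smooth fibers of projective degenerations of type III form finitely many deformation types.
\end{theorem}

The type is read from a dlt minimal model (Definition \ref{model}), so the degeneration need not have a normal crossing model with trivial canonical class. As a special case we obtain:

\begin{corollary}\label{cor}
The smoothings of projective $d$-semistable Calabi--Yau threefolds of type III, with any number of components, form finitely many deformation types, hence finitely many diffeomorphism types.
\end{corollary}

Let us compare this with earlier results. M.\ Gross proved birational boundedness for elliptic Calabi--Yau threefolds (\cite{Gr}), and boundedness is now known for all fibered ones (\cite{FHS,EFGMS}). Degenerations of type III are expected to be mirror to elliptic fibrations, so Theorem \ref{main} is a mirror counterpart of Gross's theorem. It applies to threefolds of Picard number one, which have no fibration. Recently K.\ Xu bounded the Hodge numbers of all Calabi--Yau threefolds (\cite{Xu}), which leaves the degree of a polarization uncontrolled. M.-L.\ Li has proved finiteness results in which the cubic form is fixed in advance (\cite{Li}). On the side of degenerations, T.\ Sano proved birational boundedness for the boundary surfaces of plt Calabi--Yau threefold pairs (\cite{Sa}). None of these results is used here. Our bounds are not effective, and we do not treat degenerations of other types.

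The difficulty is that the dual complex can be arbitrarily large and the components of the central fiber are unbounded. We show that the dual complex is a convex integral affine disc, and we find its points farthest from the boundary. Contracting everything else gives a limit with at most two components, and this limit is bounded. Since $h^2(\mco)=0$, a line bundle of bounded degree on the limit extends to the smooth fibers.

The note is organized as follows.

Section \ref{sec2} fixes terminology and states the theorems that we quote. Section \ref{sec3} describes the central fiber and the affine structure of its dual complex.

In Section \ref{sec4} we prove convexity of the boundary, using intermediate Jacobians, and a Brunn--Minkowski inequality. Section \ref{sec5} constructs the distance to the boundary, in a way that is valid for all models at once.

In Section \ref{sec6} we pass to the limit with at most two components. Section \ref{sec7} bounds its boundary surfaces and their normal bundles by the triple point formula, and Section \ref{sec8} bounds its components. The proof is completed in Section \ref{sec9}.

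\section{Degenerations and boundedness}\label{sec2}

A degeneration is a flat projective family over a disc $\Delta$ whose fibers over $\Delta^*=\Delta\setminus\{0\}$ are Calabi--Yau threefolds. We fix a relatively ample line bundle $L$ over $\Delta^*$. We shrink $\Delta$ and make finite base changes freely. We use the minimal model program of \cite{BCHM}, which holds over $\Delta$ by \cite{Fu3}, and standard facts on log canonical (lc) centers from \cite{Ko}.

\begin{definition}\label{model}
An \emph{lc model} is a normal flat projective family $\mcW\to\Delta$ agreeing with the given one over $\Delta^*$, such that $\mcW_0$ is reduced, $(\mcW,\mcW_0)$ is lc, $K_{\mcW}\sim0$, and $L$ extends to an ample $\mbq$-line bundle. It is a \emph{good model} if the pair is dlt and the components of $\mcW_0$ are $\mbq$-Cartier. The degeneration has \emph{type III} if the dual complex $B$ of a good model is two-dimensional.
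\end{definition}

Lc models exist after base change: take the ample model of $L$ on a dlt minimal model (\cite{Fu2}). Their total spaces are klt. Their central fibers are Du Bois, so
\begin{equation}\label{vanish}
H^1(\mcW_0,\mco)=H^2(\mcW_0,\mco)=0.
\end{equation}

After base change, every lc model $\mcW$ is dominated by a good model. Indeed, take a semistable resolution with a general relatively ample divisor $V$ supported on the central fiber, and take the ample model of $K+\epsilon V$ over $\mcW$ for small $\epsilon>0$. This contracts the effective divisor $K_{\,\cdot/\mcW}$ and is an isomorphism off its support. The components are $\mbq$-Cartier because $V$ is general.

The space $B$ is the essential skeleton, and it is the same for all dlt minimal models (\cite{NiXu}). A base change rescales it. By base change and toroidal blow-ups we can make the triangulation of a good model refine any rational subdivision; we call this \emph{subdividing}. After subdividing, two good models have the same triangulation and are isomorphic at the generic points of all strata: it suffices to principalize, at those points, the ideals of the birational map and of its inverse. All points and directions in $B$ below are rational.

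The word \emph{bounded} and the letter $C$ always refer to bounds independent of the degeneration, of $L$ and of all choices. The value of $C$ may change from line to line. We quote the following results.

\begin{theorem}[V.\ Alexeev, {\cite[6.9]{Al}}]\label{alexeev}
For fixed $\epsilon>0$, the projective surfaces $M$ with $K_M\not\equiv0$ that admit an $\epsilon$-lc boundary $\Theta$ with $-(K_M+\Theta)$ nef form a bounded family.
\end{theorem}

\begin{theorem}[C.\ Birkar, \cite{Bi1,Bi2}]\label{birkar}
Fix $\epsilon,r>0$.
\begin{enumerate}
\item Consider projective $\epsilon$-lc threefold pairs $(U,\Theta)$ with a contraction $g:U\to Z$ such that $-K_U$ is big over $Z$ and $K_U+\Theta\sim_{\mbq}g^*G$. Assume that $Z$ has a very ample divisor $G'$ with $G'^{\dim Z}\le r$ and $G'-G$ ample. Then the varieties $U$ form a bounded family.
\item The Calabi--Yau threefolds carrying a nef and big line bundle of volume at most $r$ form a bounded family.
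\end{enumerate}
\end{theorem}

\begin{theorem}[C.\ Hacon, J.\ McKernan, \cite{HaMc}]\label{rcc}
Let $Y\to W$ be a projective birational morphism of normal varieties. If $W$ is klt, the fibers are rationally chain connected. If $(Y,D)$ is dlt and $K_Y+D\sim0$, the fibers are rationally chain connected modulo $D$.
\end{theorem}

\section{The case of type III}\label{sec3}

Let $\mcX$ be a good model of a degeneration of type III. We write $Y_x$, $D_e$ and $\tau_\sigma$ for the strata attached to a vertex $x$, an edge $e$ and a triangle $\sigma$ of $B$. Each stratum, together with its smaller strata, is a dlt pair with trivial log canonical divisor. All minimal strata have the same dimension (\cite[4.40]{Ko}), so they are the elliptic curves $\tau_\sigma$. The differents have no fractional part. Hence $(\mcX,\mcX_0)$ has normal crossings along each $\tau_\sigma$ and at the generic point of every curve in each $D_e$.

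By the classification of anticanonical pairs, either $D_e$ is rational and contains one triple curve $\tau$, with $\tau^2\le9$, or it is a cylinder in the following sense.

\begin{definition}
A \emph{cylinder} is a Du Val surface $S$, ruled over an elliptic curve, with disjoint sections $\tau^+,\tau^-$ in its smooth locus such that $K_S+\tau^++\tau^-\sim0$.
\end{definition}

The minimal resolution of a cylinder is obtained from a split $\mbp^1$-bundle by blowing up points on the two sections. So $\mbc^*$ acts on $S$, the fibers are reduced chains, and the cone of curves is generated by $\tau^\pm$ and the components of fibers. Let $F$ be the fiber class, and put $\alpha=(\tau^+)^2$, $\beta=(\tau^-)^2$. The classes $\tau^+-\tau^--\alpha F$ and $\tau^--\tau^+-\beta F$ are effective and vertical. Hence for a relatively nef class $L$,
\begin{equation}\label{cyl}
\alpha+\beta\le0,\qquad \alpha\,(L\cdot F)\le L\cdot(\tau^+-\tau^-)\le-\beta\,(L\cdot F).
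\end{equation}
Cylinders with bounded $\alpha,\beta$ are bounded. So are the graphs of isomorphisms between them, since these permute the generators of the cone of curves.

The link of a vertex is connected (\cite[4.37]{Ko}). So $B$ is a compact surface, and $D_e$ is a cylinder exactly when $e$ is an interior edge. We denote its general ruling by $f_e$.

\begin{lemma}\label{structure}
\begin{enumerate}
\item If $x\in\partial B$, then $Y_x$ is rationally connected.
\item If $x\notin\partial B$, then $Y_x$ is fibered over an elliptic curve $A_x$, which every stratum of $Y_x$ dominates. The minimal resolution $M_x$ of the geometric generic fiber is a rational surface with an anticanonical cycle.
\item If the smooth fibers have finite fundamental group, then $B$ is a disc.
\end{enumerate}
\end{lemma}

\begin{proof}
Every stratum of $Y_x$ dominates the base of its maximal rationally connected fibration (\cite[\S2]{KoXu}). So this base is a point or an elliptic curve, and it is a point if some $D_e\subset Y_x$ is rational. If it is a point, then $H^1(\mco)$ of the boundary of $Y_x$ vanishes, so the link is not a circle. This proves (1) and (2).

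By (\ref{vanish}), $H^1(B,\mbc)=H^2(B,\mbc)=0$, so $B$ is a disc or $\mathbb{RP}^2$. In the second case an \'etale double cover of $\mcX$ has dual complex $S^2$. Its smooth fibers have $h^1(\mco)=h^2(\mco)\neq0$, hence infinite fundamental group.
\end{proof}

Calabi--Yau threefolds with infinite fundamental group are classified and form finitely many deformation types (\cite{OgSa,HaKa}). \emph{From now on $B$ is a disc.}

For interior $x$, let $k_x$ be the degree of $\tau_\sigma\to A_x$. The boundary cycle of $M_x$ consists of $k_x$ copies of each $f_e$, which the Galois group permutes by rotations. A sum over $e$ on $M_x$ includes all copies.

We give $B$ the integral affine structure familiar from $K3$ surfaces (\cite{GHK,EnFr}). Triangles are standard. If the interior edge $e=xy$ has opposite vertices $u,u'$, then
$$(u-x)+(u'-x)=-(D_e\cdot f_e)_{Y_x}\,(y-x).$$
This is symmetric in $x,y$ by the triple point formula. An interior vertex is \emph{singular} if $k_x>1$ or $M_x$ with its cycle is not toric. Subdividing does not change the structure or add singular points. A sector at $x$ has angle at most $\pi$ if and only if the matrix $(D_{e'}\cdot f_e)$ of the edges strictly inside it is negative semidefinite.

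Let $h$ be a function that is linear on triangles. At $x$, put $\partial_eh=h(y)-h(x)$ for $e=xy$. Then $h$ is concave along $e$ if and only if $-\sum_{e'}\partial_{e'}h\,(D_{e'}\cdot f_e)\ge0$. If this number is positive, we call $e$ a \emph{crease}.

The affine structure depends on the model. The next lemma controls this dependence.

\begin{lemma}\label{compare}
Let $\mcX,\mcX'$ be good models that are isomorphic at the generic points of all strata, and let $x$ be an interior vertex. Then $M'_x$ is obtained from $M_x$ by blow-ups and blow-downs at smooth points of the boundary cycle. On each $f_e$ only one of the two operations occurs.
\end{lemma}

\begin{proof}
The two ample extensions of $L$ differ by a divisor $V=\sum a_yY_y$. The segment between them has finitely many ample models. All of them are isomorphic at the generic points of the strata, so they are dlt. At each wall, $V$ is negative on the curves contracted on the first side and positive on those contracted on the second side.

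On the generic fiber over $A_x$, a contracted curve meets the boundary in at most one point, and $V$ restricts to $\sum_y(a_y-a_x)f_{xy}$. So blow-downs occur only on those $f_{xy}$ with $a_y<a_x$, and blow-ups only on those with $a_y>a_x$.
\end{proof}

Record the blow-ups minus the blow-downs as a divisor on $f_e$. It measures the change of the normal bundle, so it is additive for three models. By the lemma, these divisors are \emph{totally ordered} as $\mcX'$ varies.

\section{Convexity}\label{sec4}

Let $w\in\partial B$ be a vertex of some subdivision. A \emph{test threefold} at $w$ is a smooth projective threefold $V$ birational to $Y_w$ with two properties. The birational map is an isomorphism at the generic points of the triple curves. For each interior edge $e$ at $w$, the transform of $D_e$ is smooth along $f_e$, and $f_e$ meets the other $D_{e'}$ only on the triple curves.

The matrix $m(V)=(D_{e'}\cdot f_e)$ defines an affine structure on the sector of $B$ at $w$. A suitable resolution of the component $Y'_w$ of any good model is a test threefold, after subdividing.

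\begin{proposition}\label{corner}
For every test threefold, the angle at $w$ is at most $\pi$. Moreover there is a homogeneous piecewise linear function $h_w$ on the sector that is concave for all test threefolds simultaneously. It has integral slopes, is positive inside, and vanishes with primitive slope on the two boundary edges.
\end{proposition}

\begin{proof}
Identify the bases of the rulings with one elliptic curve by means of the triple curves, and let $dz$ be its holomorphic form. Let $\delta_e\in H^{2,1}(V)$ be the Gysin image of $dz$ from $D_e$. Represent the class of $dz$ by a form vanishing near the finitely many special rulings. This shows
$$\int_V\delta_e\wedge\bar\delta_{e'}=(D_{e'}\cdot f_e)\int dz\wedge d\bar z.$$
As $V$ is rationally connected, $H^3(V)$ is primitive. By the Hodge--Riemann relations, $-m(V)$ is the Gram matrix of the $\delta_e$ for a positive definite Hermitian form. This proves the first claim.

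Take test threefolds $V_1,\dots,V_r$ for a common subdivision, and a test threefold $V$ dominating them. We use the method of \cite{ClGr}. The intermediate Jacobian $J(V)$ is uniquely a product of irreducible principally polarized factors, and each $J(V_a)$ is the product of some of them. Call a factor \emph{shared} if at least two $\delta_e$ have nonzero components in it.

Every shared factor lies in every $J(V_a)$. Indeed, $V$ is dominated by a tower of smooth blow-ups of $V_a$ that avoids the generic points of the triple curves. The new factors are the Jacobians of the centers. The component of $\delta_e$ in such a factor is zero unless the center meets $f_e$, and this happens for at most one $e$.

Let $G$ be the Gram matrix of the components in the shared factors. Then $-m(V_a)-G$ is diagonal and nonnegative for each $a$. So the matrix obtained by taking the largest of the $m(V_a)$ in each diagonal place is still negative semidefinite.

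The absolute value of the determinant of such a matrix is an integer, and it is unchanged by subdividing. It drops whenever a diagonal entry is raised, because proper subchains are negative definite. Hence only finitely many raises are possible, and for some subdivision there is a largest matrix. It defines a fan whose support is a convex cone. Let $h_w$ be the minimum of the two primitive linear functions defining this cone. Lowering a diagonal entry preserves concavity, since $h_w\ge0$.
\end{proof}

Now fix a good model. A \emph{convex polygon} is a disc in $B$, or in $B$ cut along some edges, with piecewise linear boundary and all angles at most $\pi$. It may contain singular points. The count in the next proof is modeled on that of \cite{FrSc} for $K3$ surfaces.

\begin{lemma}\label{BM}
Let $Q_t$ be convex polygons, depending on $t$ in an open subset of $\mathbb R^n$. Suppose that the triangulation cuts them into convex cells with fixed combinatorial type and edge directions, and with edge lengths affine in $t$. Then $\sqrt{\area Q_t}$ is locally concave.
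\end{lemma}

\begin{proof}
For a cell $P$, let $W_P$ be the space of parallel displacements of its sides, modulo translations. By Minkowski's inequality, twice the area is a nondegenerate quadratic form on $W_P$ of positive index one. So $W=\bigoplus W_P$ has positive index $p$, the number of cells.

For an antisymmetric function $u$ on oriented interior edges, let $du\in W$ move each edge $e$ to its left by $u_e$. The orthogonal complement $\Gamma$ of all the $du$ is the subspace where the two lengths of each interior edge agree. It contains every $Q_t$, so it is enough to show that $\Gamma$ has positive index at most one.

We have
$$(du)^2=-\sum_xq_x(u).$$
Here $q_x(u)=(\sum u_ef_e)^2/k_x$ on $M_x$ if $x$ is interior to $Q_t$. Otherwise $q_x$ is the toric intersection form of the fan at $x$, which is negative semidefinite. To check the identity, choose a transversal vector along each edge, so that the neighboring edges have slopes relative to it. A corner with sides $e,e'$, determinant $m$ and slopes $\lambda,\lambda'$ contributes $2u_eu_{e'}/m-\lambda u_e^2-\lambda'u_{e'}^2$ to $q_x$, and the opposite amount to $(du)^2$.

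Let $\mcL$ be ample on $\mcX$. Impose the condition $\sum_eu_e(\mcL\cdot f_e)=0$ at each interior vertex. By Euler's formula the solutions form a space of dimension at least $p-1$. By the Hodge index theorem, $(du)^2\ge0$ on it.

The map $d$ is injective on this space. If $du=0$, each cell is translated by a vector $\xi_P$, and the forms $\det(\cdot,\xi_P)$ glue to the differential of a function that vanishes on $\partial Q_t$ and has slopes $u_e$. The maximum principle gives $u=0$.

So $\Gamma$ is orthogonal to a nonnegative subspace of dimension $p-1$, and it cannot contain a positive plane.
\end{proof}

\section{Distance to the boundary}\label{sec5}

On a plane polygon, the lattice distance to the boundary is obtained by moving the sides inward (compare \cite{MiSh}). We need a version on $B$ that is concave for all good models, because the model used later is chosen only after this function is known. For interior $x$ put
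$$H_x=-\sum_e(\partial_eh)f_e\quad\text{on }M_x.$$

\begin{proposition}\label{distance}
There is a rational piecewise linear function $h\ge0$ on $B$, with nonzero integral slopes, such that:
\begin{enumerate}
\item $h$ vanishes exactly on $\partial B$, with primitive slopes.
\item The maximum $h_0$ is attained on a point or an arc $\Sigma$.
\item At an interior point $x\notin\Sigma$ we have $k_x=1$, and the ascending directions form a nonempty open arc.
\item In every good model, $h$ is concave along all interior edges and each $H_x$ is linearly equivalent to an effective divisor. For $x\in\Sigma$, the divisor $H_x$ is nef.
\end{enumerate}
\end{proposition}

\begin{example}
For the three-component varieties of \cite{Lee1}, $B$ is a triangle. Then $h$ is the least barycentric coordinate, and $\Sigma$ is the barycenter.
\end{example}

\begin{proof}[Proof of Proposition \ref{distance}]
We construct $h$ level by level, using the affine structure of a reference model $\mcX$. Near $\partial B$ it is given by the functions $h_w$ of Proposition \ref{corner}; note that $h_w$ is linear where the angle is $\pi$.

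Say that $h$ is \emph{regular at $x$} for a good model $\mcX'$ if, after subdividing, some rational function $\vartheta$ on $M'_x$ has order $\partial_eh$ along each $f_e$ and no other poles. Then $H_x$ is equivalent to an effective divisor without boundary components, so $h$ is concave along all edges at $x$. We maintain regularity for all models. A blow-up on $f_e$ cannot create a pole of $\vartheta$ if $\partial_eh\ge0$. So by Lemma \ref{compare}, only the descending edges need attention.

\emph{Ordinary points.} Call $x$ ordinary if it is nonsingular for $\mcX$ and $h$ has at most one straight crease near $x$, transverse to the levels. On the toric surface $M_x$ take $\vartheta=z^mg(z')$, where $z'$ is the coordinate on the curve $f_e$ of the descending crease and $g$ is a polynomial. If $h$ is concave for $\mcX'$ along the descending edges, we can choose $g$ vanishing to order $r|\partial_eh|$ at each point that is blown up $r$ times. Then $h$ is regular at $x$ for $\mcX'$. Induction on the values of $h$ at the vertices of a common subdivision shows that ordinary points never destroy regularity.

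\emph{The front.} Suppose that $h$ is constructed and regular outside a compact connected set $B_c$, with $h<c$ there and $h=c$ on the frontier. Let $x$ be a frontier point. For a maximal arc $I$ of descending curves in the cycle of $M_x$, put
$$H_I=-\sum_{e\in I}(\partial_eh)f_e.$$
It is effective and has nonnegative degree on its components, so it is nef. This holds in every good model.

If there are two such arcs, their divisors are orthogonal. By the Hodge index theorem they are supported on fibers of a ruling. The cycle has degree two on that ruling, so it consists of these two arcs and two sections. Hence there are two possibilities. Either $B_c$ has at most two tangent directions at $x$, or $k_x=1$, there is one descending arc, and $B_c$ is a sector with nonempty interior at $x$.

Since $B_c$ is connected, it is either a surface with boundary or a manifold of dimension at most one. In the second case we stop and put $\Sigma=B_c$. It is not a circle, since $h$ has no local minimum inside the disc $B$.

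\emph{Crossing the front.} In the first case, let $x$ be a frontier point that is singular or is reached by several creases. Let $f_{u},f_{u'}$ be the two curves adjacent to $I$. We may assume that the complementary chain $J$ is nonempty.

For $e\in I$, concavity bounds the number of blow-ups on $f_e$ in any good model, and there are none unless $e$ is a crease. By the total order, one model has the largest set of them. Make these blow-ups on $M_x$ for all $e\in I$, and call the result $\widehat M$. The divisor $H_I$, formed with strict transforms, is nef on $\widehat M$.

We claim that $\mco(H_I)$ has a section $\vartheta$ that vanishes on $J$, is nonzero at the nodes on $I$, and vanishes on $f_u,f_{u'}$ only at their nodes with $J$. There is such a section on the boundary cycle. If $H_I$ is big, it extends because $H^1(K_{\widehat M}+H_I)=0$. Otherwise $I$ is a fiber of a ruling and $J$ lies in another fiber, and a power of a coordinate on the base does it.

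Define $h$ on the remaining sector by the orders of $\vartheta$. Then $h$ is regular at $x$ for every model, it ascends inside that sector, and it has no crease along $u$ or $u'$. At all other frontier points continue $h$ as an ordinary function. This extends $h$ beyond level $c$.

\emph{Termination.} Continue until the front reaches a singular point, creases collide, or the front meets itself. One of these occurs, at a rational level, since $B$ has finite area. Each singular point is crossed once.

Consider the nonnegative integer $\sum|\det(m,m')|$, summed over the creases crossing a level, where $m,m'$ are the slopes on the two sides. At a nonsingular collision $x$ it drops by $H_x^2$. This is positive, being twice the area of a two-dimensional Newton polygon. So the process ends.
\end{proof}

\section{A limit with at most two components}\label{sec6}

Let $v^+,v^-$ be the endpoints of $\Sigma$; they coincide if $\Sigma$ is a point. We write $v$ for either of them. Take a good model on which they are vertices, with an ample extension $\mcL$ of $L$. Let $\mcW$ be the ample model of
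$$\mcL+\lambda\sum_{x\neq v^\pm}Y_x,\qquad\lambda\gg0.$$
The sections of $\mcL$ show that the $Y_v$ are not contracted. All other components are contracted, because the orders of a section of $mL$ along two components differ by at most a fixed multiple of $m$. After perturbing $\mcL$ by a general small multiple of $Y_{v^+}$, the components of $\mcW_0$ are $\mbq$-Cartier.

\emph{From now on $\rho:\mcX\to\mcW$ is a sufficiently subdivided good model dominating $\mcW$, and $L$ is the pullback of the polarization of $\mcW$.}

Let $Z_v\to A_v$ be the ample model of $L$ on $Y_v$ over $A_v$. Let $Z$ be the disjoint union of the one or two varieties $Z_v$, and let $D$ be the image of the boundary. Then $(Z,D)$ is lc, $K_Z+D\sim0$, and all its lc centers dominate $A_v$. Rational curves on $Y_v$ are vertical over $A_v$. So by Theorem \ref{rcc},
\begin{equation}\label{inD}
\text{every curve contracted by }Z\to\mcW_0\text{ lies in }D.
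\end{equation}

Call an interior edge $e$ \emph{active} if $L\cdot f_e>0$. The components of $D$ come from the active edges at $v^\pm$. Their normalizations are cylinders. We call the images of their two sections \emph{corners}.

\begin{proposition}\label{rays}
The active edges form $\Sigma$ together with paths from $v^\pm$ to $\partial B$, called rays. The rays are disjoint except at their origins, and at least one starts at each $v$. Along a ray, $h$ decreases with slope between $1$ and $9$.

Let $S$ be the cylinder of $D$ belonging to a ray, and let $w$ be the end of the ray. One of the following holds.
\begin{enumerate}
\item \emph{(Fold)} $Y_w$ is birationally a conic bundle over $S/\iota$. Here $\iota$ is an involution of $S$ that preserves $L$, $\tau^+$ and $\tau^-$, and acts as a reflection on the elliptic base.
\item \emph{(Cone)} $S$ is a $\mbp^1$-bundle with $\alpha=\beta=0$. It is contracted to a curve along elliptic curves $\tau'\equiv k\tau^\pm$, with $k\le9$. The fibers of $Y_w$ over that curve are rational surfaces with anticanonical curve $\tau'$.
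\end{enumerate}
\end{proposition}

\begin{proof}
Over the general point of a two-dimensional lc center, $\mcW_0$ has a node, so the fiber of $\rho$ is a chain of rational curves. If $e$ is active and $\rho(D_e)$ is a curve, adjunction shows that the general fibers of $D_e$ over it are elliptic curves disjoint from the triple curves. So the triple curves never dominate $\rho(D_e)$ for active $e$.

Let $x\ne v^\pm$ be an interior vertex of an active edge $e$. By the first remark $L|_{M_x}$ is not big, so it is a multiple of a ruling. The boundary cycle has degree two on this ruling. Hence $e$ continues as exactly one active edge $e'$, possibly $e$ itself, and $\rho(Y_x)=\rho(D_e)$. Since $H_x$ is effective up to equivalence,
\begin{equation}\label{along}
\partial_eh+\partial_{e'}h\le0.
\end{equation}

Let $w$ be a boundary vertex of an active edge $e$. If $\rho(Y_w)$ is a surface, then $Y_w$ is a conic bundle. The divisor $D_e$ is horizontal, since the fibers over points of codimension one are rational. It is a bisection, since $Y_w$ cannot dominate $D_e$. If $\rho(Y_w)$ is a curve, the general connected fiber is rational with one boundary curve, or elliptic ruled with two. In the last case both lie on $D_e$, for the same reason. In all cases $D_e$ is the only boundary divisor of $Y_w$ that dominates $\rho(Y_w)$.

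The fibers of $\rho$ are connected and meet some $Y_v$. So every maximal chain of active edges reaches some $v$. By (\ref{along}), a chain that leaves $\Sigma$ keeps descending until it reaches $\partial B$. If $v^+\neq v^-$, the two components of $\mcW_0$ meet in a surface. Its chain joins $v^+$ to $v^-$, so it is $\Sigma$. A ray starts at $v$ because $H_v$ is nef and nonzero and $L|_{M_v}$ is big, so that $H_v\cdot L>0$.

If $Y_w$ is a conic bundle, the covering involution $\iota$ of the bisection changes the sign of the residue $2$-form. It also changes the sign of $dz$, since $Y_w$ has no $1$-forms. So it preserves each section. It is regular on $S$ because it preserves the ample class $L+F$. This is (1).

Elliptic ruled fibers of $Y_w$ do not occur. Otherwise, by (\ref{inD}), a fiber of $\rho$ would be a chain of elliptic ruled surfaces glued along sections, together with curves vertical over $A_v$. This contradicts Theorem \ref{rcc}. So the remaining case is (2), apart from the bound on $k$. Put $k=1$ for a fold.

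It remains to bound $k$ and the slope. Let $e$ be the last edge of the ray, and let $u$ be the boundary edge at $w$ on the side of $\tau^+$. Let $T$ be $S/\iota$ in case (1) and the base curve in case (2). Let $\eta$ be the generic point of the image of $\tau^+$ in $T$. The divisors of the sector from $e$ to $u$, other than $D_e$, lie over $\eta$. This is clear for a cone.

For a fold, $Y_w$ becomes $S\times\mbc^*$ birationally after base change to $S$. The involution is $\zeta\mapsto g/\zeta$ for a function $g$ on $S$, and the volume form is $d\log\zeta\wedge d\log\xi\wedge dz$, where $\xi$ is a local equation of $\tau^+$. So the sector consists of the monomial valuations with
\begin{equation}\label{monomial}
\ord\xi\ge0,\qquad 2\ord\zeta\ge\ord g,
\end{equation}
and the assertion follows.

Run a minimal model program over $T$ on a resolution, adding the reduced fiber over $\eta$ to the boundary. It contracts the components of this fiber that are not lc places. Resolving the result gives a test threefold for which the multiplicity in the fiber is a linear function on the sector. So the multiplicity of $D_u$ is $\mu=k\det(e,u)$. By Proposition \ref{corner}, $\partial_eh(w)\le\det(e,u)$. In view of (\ref{along}), it is enough to show $\mu\le9$.

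For a fold, (\ref{monomial}) gives $\mu\le2$. For a cone, make a base change of order $\mu$ at $\eta$ and normalize. The preimage of $\tau^+$ is the connected curve $\tau'$. Going along the chain, we see that the preimage of $D_u$ is irreducible. It is a rational surface with anticanonical curve $\tau'$, on which $\mbz/\mu$ acts faithfully and preserves the logarithmic $2$-form. So the group acts on $\tau'$ by translations.

Pass to an equivariant minimal model. On a del Pezzo surface of degree $d$, the translations have order dividing $d$. If the subgroup fixing $\tau'$ pointwise has order $m$, the quotient by it has an anticanonical curve of square $md$, so $\mu\le md\le9$. On a conic bundle, the translations preserve a class of degree two. The subgroup fixing the connected bisection $\tau'$ pointwise has order at most two, so $\mu\le4$.
\end{proof}

Suppose that $v^+\ne v^-$. Then $\Sigma$ gives a component $D^\pm$ of $D$ on each $Z_{v^\pm}$, and the two have the same normalization $S_0$. The other component of $\mcW_0$ pulls back to $D^\pm/l$, where $l$ is the length of $\Sigma$. So the $D^\pm$ are $\mbq$-Cartier and
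\begin{equation}\label{glue}
D^+|_{S_0}+D^-|_{S_0}\equiv0.
\end{equation}

\begin{proposition}\label{fiber}
There is a universal $\epsilon>0$ such that the geometric generic fiber $M$ of $Z_v\to A_v$ has an $\epsilon$-lc boundary $\Theta$ with $-(K_M+\Theta)$ nef. In particular $M$ and all its birational contractions are bounded.
\end{proposition}

\begin{proof}
Let $D_v$ be the boundary cycle of $M_v$. If $\Sigma$ is a point, all coefficients of $H_v$ are at least $1$, and those of the curves that survive on $M$ are at most $9$. Let $\Theta$ be the image of $D_v-H_v/9$. It is effective. The divisor $-(K_{M_v}+D_v-H_v/9)\equiv H_v/9$ is nef. By the negativity lemma, $(M,\Theta)$ is $\frac19$-lc.

If $\Sigma$ is an arc, the curves of $D^\pm$ have coefficient zero in $H_v$, and $H_v$ has degree at least one on them. Replace $H_v$ by its sum with $\delta$ times the pullback of $D^\pm$. By (\ref{glue}), these curves have nonnegative square on one of the two surfaces $M$. There $\delta=1$ gives a nef divisor, so that surface is bounded. Then (\ref{glue}) bounds the square on the other surface, and a universal $\delta>0$ works there too.

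The property of $\Theta$ passes to contractions of $M$. Now apply Theorem \ref{alexeev}.
\end{proof}

So the number of rays and the numbers $k_v$ are bounded. At each corner, $M$ has a cyclic quotient singularity of bounded order.

\section{The triple point formula and normal bundles}\label{sec7}

Number the rays cyclically. Let $s_j$ be the lattice length of the $j$-th ray, so that
$$h_0/9\le s_j\le h_0.$$
The active edges cut $B$ into discs; let $Q_j$ be the one between the rays $j$ and $j+1$. It is a convex polygon. This follows from Proposition \ref{corner} on $\partial B$. At the other vertices, the curves inside the sector are orthogonal to the nonzero nef class $L$.

Call $Q_j$ \emph{long} if it contains an edge of $\Sigma$, and \emph{short} otherwise. Let $S_j$ be the cylinder of the $j$-th ray, with $\tau_j^+$ facing $Q_j$ and $\tau_j^-$ facing $Q_{j-1}$. Let $\alpha_j,\beta_j$ be the squares of these sections.

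\begin{lemma}\label{flux}
The cylinders $S_j$ of the rays are bounded.
\end{lemma}

\begin{proof}
Let $Q_j$ be short, and let $p_j$ be the length of $Q_j\cap\partial B$. The three squares of a triple curve in the adjacent surfaces add up to zero. Sum this over the triangles of $Q_j$. An edge inside $Q_j$ contributes at most $0$, and an edge of $\partial B$ at most $9$. For $e$ on the $j$-th ray there is a birational morphism $D_e\to S_j$, so $e$ contributes at most $\alpha_j$. Hence
\begin{equation}\label{short}
s_j\alpha_j+s_{j+1}\beta_{j+1}\ge-9p_j.
\end{equation}

For $0\le c<h_0$, the set $Q_j\cap\{h\ge c\}$ is a convex polygon. It is a disc because the ascending directions in $Q_j$ form a nonempty arc at each point other than $v$. Its area $a(c)$ is a $C^1$ function with $a'(0)=-p_j$. By Lemma \ref{BM}, $\sqrt{a(c)}$ is concave.

Near $h_0$ we have $a(c)=a_0(h_0-c)^2$, and $a_0$ is bounded. Indeed, $H_v$ is nef and its image on $M$ is bounded. So on the toric cone of a corner of $M$, its coefficients form a positive convex function with integral slopes. Nefness on the two adjacent curves bounds these slopes, which leaves finitely many such functions. Concavity now gives
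\begin{equation}\label{per}
p_j\le2\area(Q_j)/h_0\le Ch_0.
\end{equation}

If $Q_j$ is long, let $d,d'$ be the orders of the singularities at its two corners. Intersecting (\ref{glue}) with the corner gives
\begin{equation}\label{long}
\alpha_j/d+\beta_{j+1}/d'=0.
\end{equation}

So in all cases $c_j\alpha_j+\beta_{j+1}\ge-C$ with $1/C\le c_j\le C$. Together with (\ref{cyl}), this gives
$$\alpha_{j+1}\le c_j\alpha_j+C,\qquad c_j\beta_j\le\beta_{j+1}+C.$$
Since $\sum_jL\cdot(\tau_j^+-\tau_j^-)=0$, (\ref{cyl}) also shows that some $\alpha_j$ and some $\beta_j$ are nonpositive. Going around the cycle, all of them are bounded above, and then also below.
\end{proof}

The divisor $D$ is $\mbq$-Cartier at the generic point of every curve in it. So the branch $S_j$ of $D$ has a normal class $N_j$, a $\mbq$-divisor class on $S_j$. It differs from $D|_{S_j}$ by bounded multiples of $\tau_j^\pm$. The number $N_j\cdot F$ is bounded by Proposition \ref{fiber}.

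\begin{proposition}\label{normal}
For a cone, $N_j\cdot\tau_j^\pm\ge-9$. For a fold, the class
$$N_j+\iota^*N_j+C(\tau_j^++\tau_j^-+F)$$
is pseudo-effective.
\end{proposition}

\begin{proof}
For an inner vertex $x$ of the ray, $Y_x\to S_j$ is a conic bundle with two disjoint sections. We restrict it to curves in $S_j$ and use the following fact. On a smooth ruled surface with sections $s,s'$, the number $-(s-s')^2$ is a sum of nonnegative local terms. If the sections are joined in a fiber by a chain with multiplicities $y_0,\dots,y_n$, the local term is $\sum1/(y_iy_{i+1})$.

For a cone, restrict to a general $\tau'$, which misses the triple curves. Adding the triple point formulas along the ray shows that $-N_j\cdot\tau'$ is at most the square of $\tau'$ in a rational fiber of $Y_w$, hence at most $9$.

Now let the ray be a fold.

\emph{A formula for $N_j$.} Define a piecewise linear function $y\ge0$ on $Q_j$ near the ray, vanishing on the ray. At a vertex $x\neq v$ of the ray, $\partial_ey$ is the multiplicity of $D_e$ over $\tau_j^+$, or over its image in $S_j/\iota$ if $x=w$. At $v$, it is the primitive linear function on the toric cone of the corner of $M$ that vanishes on the ray. These definitions agree, since $y=1$ at the apex of each triangle with a side on the ray. At each vertex, a multiple of $y$ is given by the orders of a function that is regular along the relevant $f_e$. So $y$ is concave.

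Let $r_x=\sum1/(yy')$, summed over the triangles of $Q_j$ at $x$ with no side on the ray, where $y,y'$ are the values at the two other vertices. Put
$$a_j=\sum_xr_x-s_j,$$
and define $b_j$ in the same way on the side of $Q_{j-1}$. We claim that
\begin{equation}\label{T1}
N_j+\iota^*N_j+16F\equiv2a_j\tau_j^++2b_j\tau_j^-+G,
\end{equation}
where $G$ is effective and contains neither $\tau_j^\pm$.

Restrict to the preimage of a general very ample curve in $S_j/\iota$, and add the triple point formulas for the $s_j$ edges. Each edge contributes $-\tau_j^+-\tau_j^-$. An inner vertex contributes an effective divisor with coefficient $r_x$ along $\tau_j^+$. So does the passage from $Y_v$ to $Z_v$, by the toric formula for the pullback of $S_j$.

At $w$, contract each fiber off the boundary to a smooth conic, keeping the bisection smooth, and make a base change to the bisection. The two resulting sections meet at the ramification points, and over $\tau_j^+$ they are joined by the doubled chain. So $w$ contributes an effective divisor with coefficient $r_w$ along $\tau_j^+$, minus twice the ramification divisor of $\iota$. That divisor lies in four fibers. The same holds along $\tau_j^-$, and symmetrizing gives (\ref{T1}).

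Intersecting (\ref{T1}) with $F$ gives
\begin{equation}\label{ab}
a_j+b_j\le C.
\end{equation}
Let $d=G\cdot F$. Degenerating $G$ by the $\mbc^*$-action shows that $G-d\tau_j^+$ and $G-d\tau_j^-$ are pseudo-effective, and so are their convex combinations. So the proposition holds if $a_j,b_j\le C$. It also holds if $\alpha_j=\beta_j=0$, since then $\tau_j^+\equiv\tau_j^-$.

\emph{The remaining case.} Suppose that $b_j$ is very large; the case of $a_j$ is symmetric. If the ray $j+1$ is also a fold, let $y'$ be its function on $Q_j$. For small $t,t'\ge0$, the area of $Q_j\cap\{y\ge t,\ y'\ge t'\}$ is
$$\area(Q_j)-s_jt-s_{j+1}t'-\tfrac12(a_jt^2+b_{j+1}t'^2)+\gamma tt'$$
with $0\le\gamma\le1$. By Lemma \ref{BM}, its square root is concave. Therefore
\begin{equation}\label{twist}
-2a_j\area(Q_j)\le s_j^2,\qquad
\frac{a_j}{s_j^2}+\frac{b_{j+1}}{s_{j+1}^2}\ge-\frac2{s_js_{j+1}}.
\end{equation}
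The first inequality does not need $y'$.

By (\ref{ab}) and (\ref{twist}), $-a_j$ is very large, then $b_{j+1}$, then $-a_{j+1}$, and so on as long as the rays are folds. For each such fold $i$ we claim
\begin{equation}\label{signs}
\alpha_i\le0\ \Rightarrow\ \beta_{i+1}\ge0,\qquad
\alpha_i<0\ \Rightarrow\ \beta_{i+1}>0.
\end{equation}
If $Q_i$ is long, this is (\ref{long}). If it is short, (\ref{per}) and (\ref{twist}) give $9p_i\le9h_0/|a_i|<h_0/9$. The claim then follows from (\ref{short}), since $\alpha_i$ and $\beta_{i+1}$ are integers.

Suppose that we reach a cone $i+1$. Then $L\cdot\tau_i^+=0$ while $L$ is big on $S_i$, so $\alpha_i<0$. As $\beta_{i+1}=0$, this contradicts (\ref{signs}).

So all rays are folds, and (\ref{signs}) holds around the whole cycle. Some $\alpha_i$ is nonpositive, so all $\beta_i\ge0$ by (\ref{cyl}) and (\ref{signs}). If one $\beta_i$ were positive then all would be, whereas some $\beta_i$ is nonpositive. Hence all $\beta_i$ vanish, and then so do all $\alpha_i$. This case was treated above.
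\end{proof}

\section{Boundedness of the components}\label{sec8}

\begin{theorem}\label{bounded}
The pairs $(Z,D)$ form a bounded family.
\end{theorem}

The lc centers of $(Z_v,D)$ dominate $A_v$ and the generic fiber is klt. So $Z_v$ carries a klt boundary and has a small $\mbq$-factorialization. On it, consider the ample models over $A_v$ of
$$L_t=L+tK\equiv L-tD,\qquad 0\le t\le t_*,$$
where $t_*$ is the pseudo-effective threshold. They form a diagram
$$Z_v=Z_0\leftarrow U_0\to Z_1\leftarrow U_1\to\cdots\leftarrow U_r\to Z_{r+1}=T.$$
The $U_i$ belong to open intervals of $t$, and the $Z_i$ to the walls between them. The map $U_i\to Z_i$ is small and $-D$ is ample over $Z_i$, while $D$ is ample over $Z_{i+1}$. Finally $\dim T\le2$.

All these models are crepant for $K+D$. A divisor that is vertical over $A_v$ is not an lc place, so its log discrepancy is at least $1$. Hence the $U_i$ are $\epsilon$-lc by Proposition \ref{fiber}. Their generic fibers are bounded and change at boundedly many walls.

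The normalization $S$ of a component of $D\subset U_i$ is a cylinder. Put $N=D|_S$. Since $U_i$ is smooth at the generic point of each curve in $D$ other than a corner, $N$ has bounded denominators.

\begin{lemma}\label{step1}
The cylinders on all the $U_i$ are bounded, and so are the degrees $D\cdot\tau$ on the corners. Apart from boundedly many walls, called special, the generic fiber and the minimal resolutions of the cylinders do not change.
\end{lemma}

\begin{proof}
Let $\tau$ be a corner between $S$ and $S'$. On a $\mbq$-factorial dlt modification, their transforms are joined by a chain of cylinders $S^0,\dots,S^n$. Let $m_a>0$ be the multiplicities in the pullback of $D$, so $m_0=m_n=1$. Then
$$D\cdot\tau=m_a(\tau^2)_{S^{a+1}}+m_{a+1}(\tau^2)_{S^a}$$
for each $a$, where $\tau$ stands for $S^a\cap S^{a+1}$. Divide by $m_am_{a+1}$, sum, and use (\ref{cyl}). We get
$$d\,(D\cdot\tau)\le(\tau^2)_S+(\tau^2)_{S'},$$
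where $d$ is the order of the singularity. So if $D\cdot\tau\ge-C$ for all corners of $U_i$, the cyclic argument of Lemma \ref{flux} bounds the cylinders of $U_i$, and then $D\cdot\tau$ as well.

Let $N_*$ be the push-forward of $N$ to the cylinder on a neighboring wall. By the negativity lemma, $N\cdot\tau\ge N_*\cdot\tau$ for $U_i\to Z_i$, and $N\cdot\tau\le N_*\cdot\tau$ for $U_i\to Z_{i+1}$. The inequalities are strict if a contracted curve meets $\tau$.

Every corner of $Z_0$ lies on the cylinder of a ray. Test Proposition \ref{normal} against the nef class $\tau+CF$. This gives $D\cdot\tau\ge-C$ on $U_0$.

On a common resolution, the divisor $D_{U_i}-D_{U_{i-1}}$ is effective. So $N_*$ increases across $Z_i$ by an effective divisor. This divisor contains $\tau^\pm$ only if the generic fiber changes, and then with bounded multiplicity. Hence $D\cdot\tau$ is nondecreasing, apart from boundedly many bounded drops. This proves the first assertion by induction.

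Where the generic fiber is unchanged, a minimal resolution can change only if a contracted curve meets some $\tau$. Then $D\cdot\tau$ increases strictly. It is bounded and has bounded denominators, so this happens boundedly often.
\end{proof}

The function $\varphi$ in the next proof is the usual degree function of a polarized $\mbc^*$-surface (\cite{IlSu}).

\begin{lemma}\label{step2}
The numerical classes $N$ on all the $U_i$ are bounded.
\end{lemma}

\begin{proof}
Follow one component $S$ until it is contracted or $t=t_*$. For $0<\theta<1$ put $\tau_\theta=\theta\tau^++(1-\theta)\tau^-$. The class $L_t-(L_t\cdot F)\tau_\theta$ is represented by a vertical divisor. Let $\varphi(t,\theta)$ be the sum, over all fibers, of its least coefficient in the fiber. This number is unchanged when $L_t$ is pulled back to another cylinder. So $\varphi$ is continuous in $t$, and it is concave between walls. Put $\psi=-\partial\varphi/\partial t$.

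For general $\theta$, the least coefficient in a fiber occurs on the component where the degree of $L_t$, counted from $\tau^+$, passes $\theta(L_t\cdot F)$. Contract all other components, and let $\gamma$ be the pullback of a bounded nef class of fiber degree one. Then
$$\psi=\bigl(N-(N\cdot F)\tau_\theta\bigr)\cdot\gamma=N\cdot\gamma+O(1).$$
At a wall, $N\cdot\gamma$ does not decrease. So $\psi$ is nondecreasing in $t$, apart from bounded drops at the special walls. We show that $\psi$ is bounded by examining the two ends.

\emph{The start.} For the cylinder of a ray, $\psi\ge-C$ by Proposition \ref{normal}, since $\gamma$ is $\iota$-invariant at $t=0$. For the two copies of $S_0$, (\ref{glue}) gives
\begin{equation}\label{start}
\psi^+(0,\theta)+\psi^-(0,\theta)=O(1).
\end{equation}

\emph{The end.} Suppose that the rulings of $S$ are contracted at the end. Then $N$ is positive on all fiber components and has bounded degrees on $F$ and $\tau^+$. So $N$ is bounded there and $\psi\le C$.

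Otherwise $g:U_r\to T$ is a conic bundle and $S$ dominates $T$. The Stein factorization of the horizontal part of $D$ is a double cover of $T$ by one or two bounded cylinders. Its involution $\jmath$ preserves the union of the sections. In particular $T$ is bounded.

Let $\Gamma\subset T$ be a general very ample curve and $R=g^{-1}(\Gamma)$. The surface $R$ is Du Val, apart from bounded quotient singularities on the corners. If $\partial T$ denotes the image of the corners, then
$$D^2\cdot R-4\Gamma^2=K_R^2\le-4(K_T+\Gamma)\cdot\Gamma+C\,\partial T\cdot\Gamma.$$
So $D^2\cdot g^*\Gamma\le(C\,\partial T-4K_T)\cdot\Gamma$ for every nef class $\Gamma$. Apply this to the class that pulls back to $\gamma+\jmath^*\gamma$. As $L_{t_*}$ comes from $T$, we obtain
\begin{equation}\label{end}
\psi_S(t_*,\theta)+\psi_{\jmath S}(t_*,\theta')\le C,
\end{equation}
where $\theta'$ is $\theta$ or $1-\theta$, according to the action of $\jmath$ on the sections.

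\emph{Combining the ends.} By (\ref{end}), a lower bound for $\jmath S$ gives an upper bound for $S$. By (\ref{start}), an upper bound for one copy of $S_0$ gives a lower bound for the other. This bounds every $\psi$, unless both copies of $S_0$ satisfy $\jmath S_0=S_0$ and $\theta'=1-\theta$.

In that case (\ref{start}), (\ref{end}) and monotonicity give a number $u$ such that
$$\psi^\pm(t,\theta)=\pm u+O(1),\qquad\psi^\pm(t,1-\theta)=\mp u+O(1)$$
for all $t$. The function $\varphi^\pm(t,\theta)-\varphi^\pm(t,1-\theta)$ vanishes at $t=t_*^\pm$, and it has the same value at $t=0$ for both signs. So $t_*^+(2u+O(1))=t_*^-(-2u+O(1))$, and $u$ is bounded.

\emph{Conclusion.} Fix a general $t$ between two walls. Let $P$ be the part of a fiber between $\tau^+$ and a node. When $\theta(L_t\cdot F)$ passes $L_t\cdot P$, this node makes $\psi$ jump by a positive integral multiple of $N\cdot P-\theta(N\cdot F)$. Since $t$ is general, nodes with the same $L_t\cdot P$ have the same $N\cdot P$, so the jumps do not cancel. Hence every $N\cdot P$ is bounded, and so is $N$.
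\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Every nontrivial fiber of $U_{i-1}\to Z_i$ meets $D$, and its preimage lies in the support of $D_{U_i}-D_{U_{i-1}}$. So at a nonspecial wall some $N$ increases by a nonzero effective class. By Lemmas \ref{step1} and \ref{step2}, the number $r$ is bounded.

We now go backward from $T$, which is an elliptic curve or a bounded surface. Suppose that $Z_{i+1}$ is bounded, with a bounded very ample divisor $G$. On $U_i$, the divisor $D$ is nonnegative on curves outside $D$ and positive on curves contracted to $Z_{i+1}$. It is at least $-C$ on the generators of the cones of curves of the cylinders. So $D+mG$ is ample for a bounded $m$. Apply Theorem \ref{birkar}(1) with a general $\Theta\sim_{\mbq}D+mG$. It shows that $U_i$ is bounded, and hence so are $D\in|-K_{U_i}|$ and the Albanese map $U_i\to A_v$.

It remains to pass from $U_i$ to $Z_i$. The contracted curves are $D$-negative and vertical, so they are among the finitely many components of reducible fibers of the cylinders. We use Noetherian induction on a family of the $U_i$ with these curves marked. We may assume that the cylinders have constant type.

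For one member, let $G$ be the pullback of a sufficiently ample divisor on $Z_i$. Since $H^2(\mco_{U_i})=0$ and $H^1(G)=0$, it extends over an \'etale neighborhood as a base point free divisor. We may assume that $G$ minus a fiber over $A_v$ is also base point free, and that $G-\delta D$ stays ample for some $\delta>0$. So on nearby members $G$ contracts only vertical curves in $D$, hence exactly the marked ones. Thus the $Z_i$ over this neighborhood are bounded. After boundedly many steps we reach $Z_0$.
\end{proof}

\section{Proof of the main theorem}\label{sec9}

Let $\mathcal R\subset Z\times Z$ be the reduced equivalence relation defined by the surjection $Z\to\mcW_0$.

\begin{lemma}\label{relation}
The relations $\mathcal R$ form a bounded family.
\end{lemma}

\begin{proof}
The semi-log canonical variety $\mcW_0$ is the quotient of its normalization by the relation generated by the involution of the conductor (\cite[Chapter 5]{Ko}). By (\ref{inD}) and Proposition \ref{rays}, $\mathcal R$ is therefore generated by:
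\begin{itemize}
\item the elliptic fibrations of the cones;
\item the contractions of some corners;
\item the involutions of the folds;
\item the identification of the two copies of $S_0$.
\end{itemize}
Each of these is bounded; for the first we use $k\le9$. They interact only along the corners. So we need only consider a region $Q_j$ whose corners are not contracted. Both of its rays are then folds.

The rulings identify all triple curves of $Q_j$ with one elliptic curve $\tau$, compatibly with $\rho$. The two folds act on $\tau$ by reflections, and we must bound the order of their product.

The strata along $Q_j\cap\partial B$, other than the two components at the ends of the rays, map onto the curve $\rho(\tau)$. For each edge $e$ there, the rational surface $D_e$ is fibered in conics with bisection $\tau$. This defines a reflection of $\tau$. The first and the last of these reflections are those of the folds.

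Suppose that the reflections of two edges meeting at $w$ have a product of order $n$. The generic fiber of $Y_w$ over its base curve is a geometrically rational surface with an anticanonical cycle. The Galois group contains a rotation of order $n$ of that cycle. A minimal model over the function field is a del Pezzo surface or a conic bundle. In the first case the cycle has at most nine components, and in the second it has at most two horizontal ones. The rotation permutes them freely, so $n\le9$.

Hence the product of the two fold reflections is a sum of translations of order at most $9$. Its order divides $2520$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\mcW_0$ has a nef line bundle whose cube is positive and bounded. By Theorem \ref{bounded} and Lemma \ref{relation}, the triples $(Z,D,\mathcal R)$ are among the fibers of a family over a scheme of finite type. We argue by Noetherian induction on the base.

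Topologically $\mcW_0=Z/\mathcal R$. By proper cohomological descent, $H^2(Z/\mathcal R,\mbz)$ is computed from finitely many of the varieties of pairwise related tuples in $Z^n$. So after stratifying the base we may assume that the images of
$$H^2(Z_s/\mathcal R_s,\mbz)\longrightarrow H^2(Z_s,\mbz)$$
form a local subsystem. We may also assume that the family is flat and that the cylinders have constant type.

Take a member $s_0$ that comes from a degeneration, and let $G$ be the pullback of an ample line bundle on its $\mcW_0$. It is nef, big on each component, and ample over the $A_v$. Since $H^2(Z,\mco_Z)=0$, it extends to line bundles $G_s$ over a connected \'etale neighborhood. After shrinking, every $G_s$ is ample over the $A_v$. It is nef on $D_s$, because its degrees on the corners are constant. It is nef for very general $s$, with positive cube on each component. So it is big for every $s$ by semicontinuity.

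Let $s$ be another member that comes from a degeneration. Choose an effective $G'\sim_{\mbq}G_s$. For small $\delta>0$, the pair $(Z_s,D_s+\delta G')$ is klt outside $D_s$, and its log canonical class is $\delta G_s$. By the cone theorem (\cite[Theorem 1.1]{Fu1}), the closed cone of curves is generated by $G_s$-nonnegative classes, classes from $D_s$, and rational curves. Rational curves are vertical over $A_v$. Hence $G_s$ is nef.

The class of $G_s$ comes from $H^2(\mcW_0,\mbz)$, which is the Picard group by (\ref{vanish}). So this $\mcW_0$ has a nef line bundle with cube $G^3$. Finitely many neighborhoods cover all members, which proves the claim.

By (\ref{vanish}) again, the line bundle extends to $\mcW$ after shrinking $\Delta$. On a very general smooth fiber it is nef, with the same positive bounded cube. By Theorem \ref{birkar}(2), these fibers lie in a bounded family. They therefore have finitely many deformation types, and so do all the smooth fibers.
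\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The central fiber of the semistable smoothing has $H^1(\mco)=H^2(\mco)=0$. So an ample line bundle on it extends, and the total space has trivial canonical class. The smoothing is thus a projective dlt minimal model with two-dimensional dual complex, and Theorem \ref{main} applies.
\end{proof}

\end{document}
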